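\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{float}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{proABC}[thmABC]{Proposition}

\newtheorem*{conj}{Factorisation Conjecture}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The factorisation conjecture for codes]{A Counterexample to
  Sch\"utzenberger's Factorisation Conjecture for Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Sch\"utzenberger conjectured that every finite maximal
  variable-length code is factorising.  We disprove this over every
  finite alphabet with at least two letters.  The counterexamples form
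  an explicit infinite family, whose smallest member is a binary code
  with $433$ words.  They are built from a tower of three polynomials,
  which can be recovered from the code.
\end{abstract}

\maketitle

\section{Introduction}

A code is often best understood by splitting it into simpler pieces.
For variable-length codes the simplest pieces are the prefix codes and
the suffix codes, which are described by trees.  It is an old question
whether every finite maximal code arises from a prefix-like part and a
suffix-like part.

Let $A$ be a finite alphabet.  A set $X$ of non-empty words over $A$ is
a \emph{code} if no word can be written in two ways as a product of
elements of $X$.  It is \emph{maximal} if it lies in no larger code
over $A$.  We write $X^*$ for the monoid generated by $X$.  The code
$X$ is \emph{factorising} if there are sets $P, S \subseteq A^*$ such
that each word $w \in A^*$ has exactly one expression
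$$
w = smp \qquad \text{with $s \in S$, $m \in X^*$, $p \in P$.}
$$
If sets are identified with the formal sums of their elements, this
says that
\begin{equation}\label{equ:fact}
  X - 1 = P(A-1)S.
\end{equation}
For example, a finite maximal prefix code is factorising, with $S = 1$
and $P$ the set of inner nodes of its tree.  The following statement
goes back to work of Sch\"utzenberger in the 1960s and is one of the
central problems of the subject; see \cite[Chapter~14]{BePeRe10}.

\begin{conj}
  Every finite maximal code is factorising.
\end{conj}

Sch\"utzenberger~\cite{Sc65} factorised $X-1$ in commuting variables.
Reutenauer~\cite{Re85} proved that, for every finite maximal code $X$,
equation \eqref{equ:fact} has a solution in non-commutative polynomials
$P,S$ with integer coefficients.  Thus the conjecture is a statement
about signs.  Over the alphabet $\{a,b\}$ it is known to hold if a
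fixed letter occurs in each codeword at most once~\cite{Re77}, at most
twice~\cite{DeRe86}, or at most three times~\cite{De93}.
De~Felice~\cite{De13} also settled the case of four occurrences,
provided that $X$ contains a power of the other letter with prime
exponent.  To our knowledge, the general case has remained open.

\medskip

Our main result is that the conjecture is false.

\begin{thmABC}\label{thm:main}
  Over every finite alphabet with at least two letters there are
  infinitely many finite maximal codes which are not factorising.
\end{thmABC}

The binary examples are given by a closed formula; see
\eqref{equ:defX}.  They miss the conjecture by a single sign.

\begin{thmABC}\label{thm:family}
  For each integer $k \geq 2$ there is a maximal code $X(k)$ over
  $\{a,b\}$ with the following properties.
  \begin{enumerate}
  \item It has $162k + 109$ words.  Each has length at most $6k+10$ and
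    contains the letter $a$ at most ten times.
  \item It satisfies \eqref{equ:fact}, where $S$ is a set of $27$ words
    and $P$ is a polynomial with one coefficient equal to $-1$ and all
    others in $\{0,1\}$.
  \item It is not factorising.
  \end{enumerate}
\end{thmABC}

A code is \emph{commutatively prefix} if it can be turned into a prefix
code of the same size by rearranging the letters within each word.
Factorising finite codes have this property.  Shor~\cite{Sh85} found a
non-maximal code which lacks it.  The assertion that all finite maximal
codes are commutatively prefix is a weaker conjecture, due to Perrin
and Sch\"utzenberger; see \cite[Section~14.6]{BePeRe10}.  Our examples
do not decide that conjecture.

\begin{proABC}\label{pro:further}
  Each code $X(k)$ is commutatively prefix and has degree $1$, that is,
  it is synchronising.
\end{proABC}

Our strategy has a parallel in another part of coding theory.  Bienert and
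Klopsch~\cite{BiKl10} prescribe the automorphism group of a cyclic code
by building the code in layers.  They then recognise the layers from
indecomposable codewords of small weight, and this excludes any
unintended symmetry.  Our argument is similar, with factorisations in place
of automorphisms, although none of their theorems is needed.  The set
$S$ is a product of three layers, and the short codewords force any
factorisation by sets to reproduce all three, up to commutation of
letters.  The negative coefficient of $P$ can then no longer be
avoided.

\medskip

\noindent
\textit{Organisation.} Section~\ref{sec:preliminary} fixes notation,
defines $X(k)$ and recalls a criterion for a polynomial to be a maximal
code.  Section~\ref{sec:codes} establishes parts (1) and (2) of
Theorem~\ref{thm:family}.  In Section~\ref{sec:commutative} we study
commutative images and prove Proposition~\ref{pro:further}.
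Section~\ref{sec:recover} completes the proofs of
Theorems~\ref{thm:main} and~\ref{thm:family}.
Section~\ref{sec:examples} displays the smallest example and explains
the idea behind the formulae.

\section{Preliminaries and the construction}\label{sec:preliminary}

\subsection{Words and polynomials}\label{sec:prel_general}

The empty word is denoted by $1$.  We work in the ring
$\Z\langle A \rangle$ of polynomials in the non-commuting variables
$A$, and in the corresponding ring of formal power series.  The
\emph{support} $\supp(F)$ of a series $F$ is the set of words with
non-zero coefficient.  We write $F \geq 0$ if no coefficient is
negative.  A set of words is identified with the sum of its elements.
A series with constant term $\pm 1$ is invertible, and for a code $X$
we have $X^* = (1-X)^{-1}$.  In particular, $A^* = (1-A)^{-1}$.

The \emph{commutative image} $\ov{F}$ is obtained from $F$ by letting
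the variables commute.

\subsection{The polynomials $X(k)$}\label{sec:prel_X}

Let $A = a+b$, fix an integer $k \geq 2$, and put
$$
x := b^k, \qquad y := ax = ab^k.
$$
The three layers of our tower are
$$
F_1 := 1 + x(1+y), \qquad F_2 := 1 + Aa, \qquad F_3 := 1 + yA.
$$
We set $T := F_2F_1$ and $S := F_3F_2F_1$, and we name two differences:
\begin{equation}\label{equ:DE}
  E := S - T = yAT, \qquad D := S - F_1 = AaF_1 + E.
\end{equation}
Next let
$$
W := \sum_{j=0}^{k-1} b^j + \sum_{j=0}^{k} ab^j, \qquad
Z := \sum_{j=2}^{k-1} b^ja + \sum_{j=1}^{k-1} ab^ja.
$$
Adding $W(b-1) = x - 1 + yb - a$ and $Wa = a + Aa + Z + ya$, we obtain
\begin{equation}\label{equ:tree}
  Aa + yA + Z + x = 1 + W(A-1).
\end{equation}
Finally, we put
$$
M := AaD + yAE + ZS, \qquad N := M + xAE,
$$
and define
\begin{align}
  X = X(k) & := M + x(1+y)x(1+y) + xAaF_1 + xyE + xyAaN,
  \label{equ:defX} \\
  P & := W - xy + xyAa(W+x). \label{equ:defP}
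\end{align}
By \eqref{equ:DE} we have $D, E \geq 0$.  Hence $X \geq 0$, and $X$ has
constant term $0$.

\subsection{A criterion for maximal codes}\label{sec:criterion}

The next lemma is known; cf.\ \cite{Re85} and
\cite[Chapter~14]{BePeRe10}.  We include the short proof.

\begin{lem}\label{lem:criterion}
  Let $B$ be a finite alphabet, and let $C \in \Z\langle B \rangle$
  have constant term $0$.  Suppose that $C \geq 0$ and that
  $C - 1 = G(B-1)H$ for some $G,H \in \Z\langle B \rangle$.  Then all
  coefficients of $C$ lie in $\{0,1\}$, and $C$ is a finite maximal
  code over $B$.
\end{lem}

\begin{proof}
  Give a word $w$ the weight
  $\pi(w) := \lvert B \rvert^{-\lvert w \rvert}$, and extend $\pi$
  additively to polynomials and to sets of words.  On polynomials $\pi$
  is a ring homomorphism with $\pi(B) = 1$.  Hence $\pi(C^n) = 1$ for
  all $n \geq 0$.  Put $Y_n := \supp(C^n)$.

  The constant terms of $G$ and $H$ have product $1$.  Inverting
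  $1-C = G(1-B)H$ gives $B^* = H \bigl( \sum_n C^n \bigr) G$.  So every
  word lies in one of the sets $\supp(H) \, Y_n \supp(G)$.  As
  $\pi(B^*) = \infty$ and the supports of $G,H$ are finite, we get
  $\sum_n \pi(Y_n) = \infty$.

  We have $\pi(Y_{i+j}) \leq \pi(Y_i)\pi(Y_j)$.  If some $\pi(Y_n)$
  were less than $1$, the sum would therefore converge.  Thus
  $\pi(Y_n) = 1 = \pi(C^n)$, and all coefficients of $C^n$ lie in
  $\{0,1\}$, for every $n$.  In particular, $C$ is a set.

  If $C$ were not a code, there would be a relation
  $c_1 \cdots c_i = d_1 \cdots d_j$ between its elements with
  $c_1 \neq d_1$.  The word
  $c_1 \cdots c_i d_1 \cdots d_j = d_1 \cdots d_j c_1 \cdots c_i$ would
  then have coefficient at least $2$ in $C^{i+j}$.  So $C$ is a code.
  By the Kraft--McMillan inequality every code has weight at most $1$.
  Since $\pi(C) = 1$, the code $C$ is maximal.
\end{proof}

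\section{The codes $X(k)$ and their signed factorisations}
\label{sec:codes}

We keep the notation of Section~\ref{sec:prel_X}.  This section
contains two results.

\begin{pro}\label{pro:identity}
  In $\Z\langle A \rangle$ we have $X - 1 = P(A-1)S$.
\end{pro}

\begin{cor}\label{cor:code}
  The polynomial $X$ is a finite maximal code, and it satisfies parts
  \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:family}.  It
  contains the word $aaba$ and all words $aba\,u$ with $u \in S$.
\end{cor}

\begin{proof}[Proof of Proposition~\ref{pro:identity}]
  Write $\Delta := (A-1)S$ and $V := Aa(W+x) - 1$, so that
  $P = W + xyV$.  From \eqref{equ:DE} and \eqref{equ:tree} we get
  \begin{equation}\label{equ:M}
    \begin{split}
      M + xS & = (Aa + yA + Z + x)S - AaF_1 - yAT \\
      & = S + W\Delta - D = F_1 + W\Delta.
    \end{split}
  \end{equation}
  Moreover,
  \begin{equation}\label{equ:AE}
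    AE = AS - AT = S + \Delta - AT.
  \end{equation}
  Together these give
  $$
  N = M + xAE = F_1 - xAT + (W+x)\Delta.
  $$
  We multiply on the left by $Aa$ and add $E$.  Since $ax = y$, we have
  $AaxAT = AE$.  Using \eqref{equ:DE} and \eqref{equ:AE}, we find
  $$
  E + AaN = D - AE + Aa(W+x)\Delta = AT - F_1 + V\Delta.
  $$
  Next we multiply on the left by $y$ and add $AaF_1$.  As
  $AaF_1 + yAT = S - F_1$, this yields
  $$
  AaF_1 + yE + yAaN = S - (1+y)F_1 + yV\Delta.
  $$
  Adding $(1+y)x(1+y) = (1+y)(F_1-1)$, we arrive at
  $$
  (1+y)x(1+y) + AaF_1 + yE + yAaN = S - (1+y) + yV\Delta.
  $$
  By \eqref{equ:defX} and \eqref{equ:M} it follows that
  \[
  X = M + xS - x(1+y) + xyV\Delta = 1 + (W + xyV)\Delta. \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:code}]
  Proposition~\ref{pro:identity} and Lemma~\ref{lem:criterion} show
  that $X$ is a finite maximal code.

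  In $S = F_1 + AaF_1 + yAT$ the non-empty words of the first summand
  begin with $bb$, those of the second with $aa$ or $ba$, and those of
  the third with $ab$.  Hence $S$ is a set of $3 + 6 + 18 = 27$ words.
  No word of $W$ begins with $x$, so the three summands in
  \eqref{equ:defP} have disjoint supports.  This proves part (2).

  Substituting $a = b = 1$ in $P$ gives
  $(2k+1) - 1 + 2(2k+2) = 6k+4$.  Hence
  $\lvert X \rvert = 1 + 27(6k+4)$.  The polynomials $P$ and $S$ have
  total degrees $3k+4$ and $3k+5$, and their degrees in $a$ are $4$ and
  $5$.  This proves part (1).

  Finally, $aaba = aa \cdot ba$ occurs in $AaD$, and $aba\,u$ occurs in
  $ZS$ for $u \in S$.
\end{proof}

\section{Commutative images}\label{sec:commutative}

Solutions of \eqref{equ:fact} need not be unique, so the negative
coefficient of $P$ does not yet show that $X$ fails to be factorising.
To limit the other solutions, we pass to the unique factorisation
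domain $\Z[a,b]$.  Put $h_j := 1 + b + \dots + b^j$.  Then
$\ov{W} + \ov{x} = (1+a)h_k$, and so
\begin{equation}\label{equ:Pbar}
  \ov{P} = h_{k-1} + (h_k - b^{2k})\,a + b^{2k}h_k\,a^2(a+b)(a+1).
\end{equation}
The images of the three layers are
\begin{equation}\label{equ:Fbar}
  \begin{gathered}
    \ov{F}_1 = 1 + b^k + ab^{2k}, \qquad \ov{F}_2 = 1 + ab + a^2, \\
    \ov{F}_3 = 1 + ab^{k+1} + a^2b^k.
  \end{gathered}
\end{equation}
Note that $ab^{2k}$ has coefficient $-1$ in $\ov{P}$.

\begin{pro}\label{pro:irreducible}
  The polynomials $\ov{P}$, $\ov{F}_1$, $\ov{F}_2$, $\ov{F}_3$ are
  irreducible in $\Z[a,b]$.
\end{pro}

\begin{proof}
  The polynomial $\ov{F}_1$ is linear in $a$, and $\ov{F}_2$ is linear
  in $b$.  In both cases the two coefficients are coprime.  The
  polynomial $\ov{F}_3$ is quadratic in $a$, with constant coefficient
  $1$.  Its discriminant $b^k(b^{k+2}-4)$ has simple roots and so is
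  not a square.

  Regard $\ov{P}$ as a quartic in $a$ over $\Z[b]$, and suppose that it
  is a product of two non-units.  Its constant coefficient $h_{k-1}$
  and its leading coefficient $b^{2k}h_k$ are coprime.  Hence both
  factors have positive degree in $a$.

  The polynomial $h_k$ has $k$ distinct complex roots.  If $\zeta$ is
  one of them, then $\zeta^{k+1} = 1$ and
  $$
  \ov{P}(a,\zeta) = -\zeta^k (1 + \zeta^k a).
  $$
  As $\zeta$ is a simple root of $b^{2k}h_k$, exactly one of the two
  factors keeps its degree in $a$ under the substitution $b = \zeta$.
  That factor must be linear, and the other one is cubic.

  Write the linear factor as $\alpha + \beta a$ with
  $\alpha,\beta \in \Z[b]$.  We have just seen that
  $\beta(\zeta) \neq 0$ for every root $\zeta$ of $h_k$.  Since $\beta$
  divides $b^{2k}h_k$, we may assume after a change of sign that
  $\beta = b^j$ with $0 \leq j \leq 2k$.  Comparing roots in $a$, we
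  find $\alpha(\zeta) = \zeta^{j-k} = \zeta^{j+1}$ for every $\zeta$.

  Now $\alpha$ divides $h_{k-1}$, so $\deg \alpha < k$ and
  $\alpha(0) \neq 0$.  Thus $\alpha$ is the remainder of $b^{j+1}$
  modulo $h_k$.  The remainders of the powers of $b$ are
  $1, b, \dots, b^{k-1}, -h_{k-1}$, repeating with period $k+1$.  This
  leaves two cases.
  \begin{enumerate}
  \item[(i)] If $\alpha = -h_{k-1}$, the linear factor vanishes at
    $(a,b) = (k,1)$.  But
    $\ov{P}(a,1) = k(1+a) + (k+1)a^2(a+1)^2$ is positive for $a > 0$.
  \item[(ii)] If $\alpha = 1$, then $j = k$ and the linear factor
    vanishes at $a = -b^{-k}$.  But \eqref{equ:Pbar} gives
    $$
    \ov{P}(-b^{-k},b) = h_k\,(1 - b^{-k})(1 + b - b^{-k}) \neq 0.
    $$
  \end{enumerate}
  Both cases are impossible, so $\ov{P}$ is irreducible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:further}]
  By Proposition~\ref{pro:identity},
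  \begin{equation}\label{equ:quotient}
    \frac{\ov{X}-1}{a+b-1} = \ov{P}\,\ov{F}_1\ov{F}_2\ov{F}_3.
  \end{equation}
  A finite code over $\{a,b\}$ is commutatively prefix if and only if
  the power series on the left has no negative coefficient; see
  \cite[Section~14.6]{BePeRe10}.  So it suffices to check that
  $$
  \ov{P}\,\ov{F}_3 = \ov{P} + ab^k(a+b)\ov{P} \geq 0.
  $$
  The negative contributions are $-ab^{2k}$ and $-a^2b^{3k}(a+b)$.  The
  first cancels against the term $ab^k \cdot b \cdot b^{k-1}$ of the
  second summand.  The second cancels against the image of $xyAax$ in
  the first summand.

  Reutenauer's theorem~\cite{Re85} states that a finite maximal code of
  degree $d$ satisfies
  $$
  X - 1 = G \bigl( d(A-1) + (A-1)Q(A-1) \bigr) H
  $$
  for some $G,H,Q \in \Z\langle A \rangle$.  Hence the substitution
  $a = 1-b$ turns the polynomial \eqref{equ:quotient} into a multiple
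  of $d$ in $\Z[b]$.  By \eqref{equ:Pbar} and \eqref{equ:Fbar}, each of
  the four factors then has leading coefficient $-1$.  So $d = 1$.
\end{proof}

\section{Recovering the layers from short codewords}\label{sec:recover}

Together with Corollary~\ref{cor:code}, the following result gives
Theorem~\ref{thm:family}.

\begin{thm}\label{thm:notfact}
  For every $k \geq 2$ the code $X = X(k)$ is not factorising.
\end{thm}

The codewords listed in Corollary~\ref{cor:code} enter through the next
lemma.

\begin{lem}\label{lem:short}
  Suppose that $P', S' \subseteq A^*$ are sets such that every word is
  uniquely a product $smp$ with $s \in S'$, $m \in X^*$, $p \in P'$.
  \begin{enumerate}
  \item Neither $a$ nor $ab$ belongs to $S'$.
  \item No non-empty word of $S$ belongs to $X^*P'$.  In particular,
    each non-empty word of $S$ has a non-empty prefix in $S'$.
  \end{enumerate}
\end{lem}

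\begin{proof}
  Factorising the empty word shows that $1 \in P'$ and $1 \in S'$.

  (1) Since $1, ba \in S$, Corollary~\ref{cor:code} shows that $X$
  contains $aba$, $aaba$ and $ababa$.  So for $s \in \{a,ab\}$ the word
  $s\,aba$ lies in $X$.  If $s$ were in $S'$, this word would have the
  two expressions $(s,aba,1)$ and $(1,s\,aba,1)$.

  (2) Let $1 \neq u \in S$, and suppose that $u = mp$ with
  $m \in X^*$, $p \in P'$.  The codeword $aba\,u$ has the expressions
  $(1,aba\,m,p)$ and $(1,aba\,u,1)$.  Hence $p = 1$ and $u \in X^*$.
  But then the codeword $aba\,u$ is a product of at least two
  codewords, which is impossible in a code.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:notfact}]
  Suppose that sets $P',S'$ as in Lemma~\ref{lem:short} exist.  Then
  $A^* = S'X^*P'$ as power series, and so $X-1 = P'(A-1)S'$.  By
  \eqref{equ:quotient},
  \begin{equation}\label{equ:compare}
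    \ov{P'}\;\ov{S'} = \ov{P}\,\ov{F}_1\ov{F}_2\ov{F}_3.
  \end{equation}
  Both factors on the left have non-negative coefficients and constant
  term $1$, so both are polynomials.  The four factors on the right are
  irreducible by Proposition~\ref{pro:irreducible}, and they also have
  constant term $1$.  Hence $\ov{S'}$ is the product of some of them.
  We determine which ones occur.

  \smallskip
  \noindent (i) \emph{The factor $\ov{P}$ does not occur.}  The
  monomial $a$ has coefficient $1$ in $\ov{P}$ and coefficient $0$ in
  each $\ov{F}_i$.  By Lemma~\ref{lem:short}~(1) it has coefficient $0$
  in $\ov{S'}$.

  \smallskip
  \noindent (ii) \emph{The factors $\ov{F}_1$ and $\ov{F}_2$ occur.}
  The words $b^k$ and $aa$ lie in $S$.  By Lemma~\ref{lem:short}~(2),
  the set $S'$ contains a non-empty power of $b$ and a non-empty power
  of $a$.  Among the polynomials \eqref{equ:Fbar}, only $\ov{F}_1$ can
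  supply the former and only $\ov{F}_2$ the latter.

  \smallskip
  \noindent (iii) \emph{The factor $\ov{F}_3$ occurs.}  Otherwise
  $\ov{S'} = \ov{F}_1\ov{F}_2$, and the terms of $\ov{S'}$ of degree at
  most $1$ in $a$ are
  \begin{equation}\label{equ:low}
    1 + b^k + ab + ab^{k+1} + ab^{2k}.
  \end{equation}
  These five monomials are distinct, because $k \geq 2$.  We apply
  Lemma~\ref{lem:short} to the words $yb = ab^{k+1}$ and $bax = bab^k$
  of $S$.

  The word $ab^{k+1}$ has a non-empty prefix in $S'$.  By
  \eqref{equ:low} this prefix is $ab$ or $ab^{k+1}$.  As
  $ab \notin S'$, we get $ab^{k+1} \in S'$.

  Now write $bab^k = smp$ with $s \in S'$, $m \in X^*$, $p \in P'$.
  Again $s \neq 1$, so \eqref{equ:low} gives $s = ba$ or $s = bab^k$.
  In the first case the word $b^k \in S$ would lie in $X^*P'$, contrary
  to Lemma~\ref{lem:short}~(2).  Hence $bab^k \in S'$.

  So $S'$ contains two different words with commutative image
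  $ab^{k+1}$.  This contradicts \eqref{equ:low}.

  \smallskip
  We conclude that $\ov{S'} = \ov{F}_1\ov{F}_2\ov{F}_3$.  By
  \eqref{equ:compare} it follows that $\ov{P'} = \ov{P}$.  This is
  impossible, because $P'$ is a set and $ab^{2k}$ has coefficient $-1$
  in $\ov{P}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $B$ be a finite alphabet containing $a$ and $b$.  Define ring
  homomorphisms between the power series rings over $A$ and $B$ as
  follows.  The map $\varphi$ fixes $a$ and sends $b$ to $B - a$.  The
  map $\psi$ fixes $a$ and $b$ and sends all other letters to $0$.
  Then $\varphi(A) = B$, $\psi(B) = A$, and $\psi \circ \varphi$ is the
  identity.

  Put $C := \varphi(X(k))$.  Then $C \geq 0$, its constant term is $0$,
  and $C - 1 = \varphi(P)(B-1)\varphi(S)$.  By
  Lemma~\ref{lem:criterion}, $C$ is a finite maximal code over $B$.  If
  $C - 1 = P'(B-1)S'$ for sets $P',S'$, then $\psi(P')$ and $\psi(S')$
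  are sets and
  $$
  X(k) - 1 = \psi(P')(A-1)\psi(S').
  $$
  This contradicts Theorem~\ref{thm:notfact}.  Since $\psi(C) = X(k)$,
  different values of $k$ give different codes.
\end{proof}

\section{Examples and remarks}\label{sec:examples}

\subsection{The code $X(2)$}

For $k = 2$ we have $x = bb$, $y = abb$ and $Z = aba$.  The code is
$X(2) = 1 + P(a+b-1)S$, where
\begin{align*}
  S & = (1 + abba + abbb)(1 + aa + ba)(1 + bb + bbabb), \\
  P & = 1 + a + b + ab + abb - bbabb \\
  & \qquad + bbabb\,(aa + ba)(1+a)(1 + b + bb).
\end{align*}
Table~\ref{tab:X2} lists its words according to the summands in
\eqref{equ:defX}.  The last column records the sum of
$2^{14-\lvert w \rvert}$ over the words $w$ in each row, and so
confirms the Kraft--McMillan equality.

\begin{table}[H]
  \begin{center}
    \begin{tabular}{|l|r|c|r|}
      \hline
      Summand & Words & Lengths & $2^{14} \cdot$ weight \\
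      \hline \hline
      $AaD$ & $48$ & $4$--$13$ & $7216$ \\ \hline
      $yAE$ & $36$ & $8$--$15$ & $492$ \\ \hline
      $ZS$ & $27$ & $3$--$14$ & $4428$ \\ \hline
      $x(1+y)x(1+y)$ & $4$ & $4$--$10$ & $1296$ \\ \hline
      $xAaF_1$ & $6$ & $4$--$9$ & $2624$ \\ \hline
      $xyE$ & $18$ & $9$--$16$ & $123$ \\ \hline
      $xyAaN$ & $294$ & $10$--$22$ & $205$ \\ \hline \hline
      $X(2)$ & $433$ & $3$--$22$ & $16384$ \\ \hline
    \end{tabular}
  \end{center}
  \caption{A finite maximal code which is not factorising}
  \label{tab:X2}
\end{table}

\subsection{The origin of the negative coefficient}

The following informal picture motivates the construction; none of the
proofs depends on it.  Let $\Omega$ be the set of right-infinite words
over $\{a,b\}$.  Up to null sets, the three layers determine subsets
$R_0 \subseteq R_1 \subseteq R_2$ of $\Omega$ through the disjoint
unions
$$
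\Omega = R_2 \sqcup yAR_2, \quad R_2 = R_1 \sqcup AaR_1, \quad
R_1 = R_0 \sqcup xR_0 \sqcup xyR_0.
$$
The last union requires $R_0$ and $yR_0$ to be disjoint, and the other
two layers are there to arrange this.  Indeed, if $y\xi \in R_1$, then
$\xi \notin AR_2$, so $\xi \in AyAR_2 \subseteq Aax\Omega$.  As
$x\Omega \subseteq R_1$, this gives $\xi \in AaR_1$ and hence
$\xi \notin R_1$.  The proof of Proposition~\ref{pro:identity} amounts
to cutting $R_0$ into finitely many copies $wR_0$, and the words $w$
form the code.

The disjointness argument needs letters to the right of $y$, and it
fails for finite words.  There both $1$ and $y$ survive the first two
steps, so the third step removes $xy$ twice.  This is the term $-xy$ in
$P$.

\subsection{Remaining questions}

We do not claim that $X(2)$ is the smallest counterexample.  Let $m$ be
least such that some non-factorising finite maximal code over $\{a,b\}$
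has at most $m$ letters $a$ in each word.  By \cite{De93} and
Theorem~\ref{thm:family} we have $4 \leq m \leq 10$, and the exact
value is not determined here.  In view of
Proposition~\ref{pro:further}, we also leave open whether every finite
maximal code is commutatively prefix.

\begin{thebibliography}{9}

\bibitem{BePeRe10} J.~Berstel, D.~Perrin and C.~Reutenauer,
  \emph{Codes and Automata}, Encyclopedia of Mathematics and its
  Applications 129, Cambridge University Press, Cambridge, 2010.

\bibitem{BiKl10} R.~Bienert and B.~Klopsch, Automorphism groups of
  cyclic codes, \emph{J.\ Algebraic Combin.} \textbf{31} (2010),
  33--52.

\bibitem{De93} C.~De Felice, A partial result about the factorization
  conjecture for finite variable-length codes, \emph{Discrete Math.}
  \textbf{122} (1993), 137--152.

\bibitem{De13} C.~De Felice, A note on the factorization conjecture,
  \emph{Acta Inform.} \textbf{50} (2013), 381--402.

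\bibitem{DeRe86} C.~De Felice and C.~Reutenauer, Solution partielle de
  la conjecture de factorisation des codes, \emph{C.\ R.\ Acad.\ Sci.\
    Paris S\'er.\ I Math.} \textbf{302} (1986), 169--170.

\bibitem{Re77} A.~Restivo, On codes having no finite completions,
  \emph{Discrete Math.} \textbf{17} (1977), 309--316.

\bibitem{Re85} C.~Reutenauer, Noncommutative factorization of
  variable-length codes, \emph{J.\ Pure Appl.\ Algebra} \textbf{36}
  (1985), 167--186.

\bibitem{Sc65} M.-P.~Sch\"utzenberger, Sur certains sous-mono\"{\i}des
  libres, \emph{Bull.\ Soc.\ Math.\ France} \textbf{93} (1965),
  209--223.

\bibitem{Sh85} P.~W.~Shor, A counterexample to the triangle conjecture,
  \emph{J.\ Combin.\ Theory Ser.\ A} \textbf{38} (1985), 110--112.

\end{thebibliography}

\end{document}
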